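\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Sel}{{\mathrm{Sel}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\PA}{P^{\mathrm{Alt}}}
\newcommand{\PV}{P^{\mathrm V}}
\newcommand{\hatphi}{{\hat\phi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Higher Selmer ranks of quadratic twists]{The distribution of higher Selmer ranks of quadratic twists of an arbitrary elliptic curve over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

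\begin{abstract}
This paper determines the distribution of the group $2\,\Sel_{2^\infty}(E^d)$ in the quadratic twist family of every elliptic curve $E/\Q$. A limiting distribution always exists, even when the 2-Selmer rank has none. We prove that from the 8-Selmer rank onward the $2^k$-Selmer ranks follow the Markov chain of random alternating matrices, and that for some curves the step from the 4-Selmer rank to the 8-Selmer rank does not. The main new case is that of a curve with a 2-isogeny preserving the two-division field, for which we find the distribution of the whole $2^\infty$-Selmer group.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Distributions of Selmer Groups}

For an elliptic curve $E/\Q$, write $\Sel(E)\subset H^1(\Q,E[2^\infty])$ for its $2^\infty$-Selmer group. We define the \textbf{$2^k$-Selmer rank} $r_k(E)$ by
\[
V_k(E)=\Sel(E)[2]\cap 2^{k-1}\Sel(E),\qquad r_k(E)=\dim_{\F_2}V_k(E).
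\]
The sequence $r_1,r_2,\dots$ determines $\Sel(E)$, and $r_2,r_3,\dots$ determines $2\,\Sel(E)$. The Cassels--Tate pairing induces an alternating form $P_k$ on $V_k(E)$ with radical $V_{k+1}(E)$. Let $\PA(j\,|\,n)$ be the probability that a uniformly random alternating form on $\F_2^n$ has a radical of dimension $j$. In the model of Bhargava, Kane, Lenstra, Poonen, and Rains \cite{BKLPR}, the $r_k$ form a Markov chain with these transition probabilities.

Consider the quadratic twists $E^d$, with $d$ squarefree and ordered by $|d|$. Heath-Brown \cite{HB2} found the distribution of $r_1(E^d)$ for the congruent number curve, and Swinnerton-Dyer \cite{SD} and Kane \cite{Kane} treated most curves with full two-torsion. In contrast, Klagsbrun and Lemke Oliver \cite{KLO} and Xiong \cite{X} showed that $r_1(E^d)$ has no limiting distribution for most curves with partial two-torsion.

Call a 2-isogeny $\phi:E\to E'$ \textbf{balanced} if $\Q(E[2])=\Q(E'[2])$. In isogeny classes without a balanced isogeny, Smith \cite{Sm1,Sm2} found the joint distribution of all the $r_k$ for a suitable curve in the class, which may depend on $d$. For curves with a balanced isogeny, he later found the distribution of $r_1$ and of the corank $\lim_k r_k$ \cite{Sm3}. That argument only partly controls the forms $P_k$, and it leaves open the distribution of $r_k$ for every $k\ge2$. Here we determine these distributions, and obtain a result with no hypothesis on the curve.

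\begin{theorem}\label{mainthm}
Let $E$ be any elliptic curve over $\Q$. Then $2\,\Sel(E^d)$ has a limiting distribution, which is described explicitly in Section \ref{pfofmain}. For this distribution and every $k\ge3$,
\[
\mathrm{Prob}(r_{k+1}=j\mid r_2,\dots,r_k)=\PA(j\,|\,r_k).
\]
There are curves for which this formula is false when $k=2$.
\end{theorem}

Theorem \ref{mainthm} rests on a finer result about balanced isogenies. A curve over $\Q$ has at most two of them, and if it has two, as $X_0(15)$ does, then each of their targets has only one \cite{CL}, \cite[\S1]{Sm3}. After possibly passing to the dual, we may therefore assume that $\phi:E\to E'$ is balanced and that $\hatphi$ is the only balanced isogeny on $E'$.

Let $\pi$ be the endomorphism $(s,s')\mapsto(\hatphi s',\phi s)$ of $\Sel(E^d)\oplus\Sel(E'^d)$, so that $\pi^2=2$. Write
\[
\ker\pi\cap\operatorname{im}\pi^n=X_n\oplus Y_n,\qquad X_n\subset\Sel(E^d),\quad Y_n\subset\Sel(E'^d),
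\]
and let $x_n$ and $y_n$ be the dimensions of $X_n$ and $Y_n$. By Lemma \ref{alg},
\begin{equation}\label{rk}
r_k(E^d)=x_{2k-2}+y_{2k-1},\qquad r_k(E'^d)=y_{2k-2}+x_{2k-1}.
\end{equation}
Fix the square class of $d$ at $2$, at $\infty$, and at the bad primes. Then $u=x_0-y_0$ is constant for all but finitely many $d$. If $E$ has a second balanced isogeny, with constant $u'$, then $-u-u'$ is even and nonnegative \cite[\S1.1]{Sm3}. In that case, let $\PV(j\,|\,n)$ be the probability that the pullback of a symplectic form under a uniformly random linear map $\F_2^n\to\F_2^{-u-u'}$ has a radical of dimension $j$.

\begin{theorem}\label{chain}
In this family of twists, $(x_n,y_n)_{n\ge0}$ converges in distribution to the following Markov chain.
\begin{enumerate}[(i)]
\item The law of $x_0$ is the limit as $M\to\infty$ of the law of the nullity of a uniformly random $(M-u)\times M$ matrix over $\F_2$, and $y_0=x_0-u$.
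\item If $n$ is even, then $x_{n+1}$ and $y_{n+1}$ are drawn independently from $\PA(\cdot\,|\,x_n)$ and $\PA(\cdot\,|\,y_n)$. The one exception is that $y_1$ is drawn from $\PV(\cdot\,|\,y_0)$ when $E$ has two balanced isogenies.
\item If $n$ is odd, then $x_n-x_{n+1}=y_n-y_{n+1}$ is the rank of a uniformly random $x_n\times y_n$ matrix over $\F_2$.
\end{enumerate}
\end{theorem}

The limiting law of $(x_0,y_0,y_1)$ in Theorem \ref{chain} is Smith's theorem \cite[\S1.1]{Sm3}, as is that of $(x_0,y_0,x_1)$, and we use these as input. The rest follows from an equidistribution theorem for the Cassels--Tate pairings.

\begin{theorem}\label{CTthm}
Fix $k\ge1$, and restrict to the twists in this family with $x_0=x$ and $r_1(E^d)=r$, assuming these have positive density. In the limit, the isomorphism class of $(V_1(E^d),X_0,P_1,\dots,P_k)$ is distributed like that of $(\F_2^r,\F_2^x,Q_1,\dots,Q_k)$, where $Q_1$ is a uniformly random alternating form on $\F_2^r$ and $Q_{j+1}$ is a uniformly random alternating form on the radical of $Q_j$.
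\end{theorem}

The difficulty is that the symbols which govern $P_k$ have no effect on its restriction to $X_0\cap V_k$. We show that this restriction is governed one level lower, on the isogenous curve, and that it can be moved there without disturbing the earlier pairings on $E$.

\begin{remark}
The overall strategy, with grids of twists and symbols depending on $k+2$ primes, is Smith's. Proposition \ref{invariance} is a version, for several isogenous curves at once, of his result on controllable tensors \cite[\S2]{Sm3}. We prove it from scratch using Fox derivatives, in the spirit of Morishita's Milnor invariants of primes \cite{Mor}. The reciprocity law in Lemma \ref{cancel} is of the kind introduced by Koymans and Pagano \cite{KP}. Unlike \cite{KLO}, we do not treat base fields other than $\Q$.
\end{remark}

\subsection{Layout}
Section \ref{bg} collects the properties of the Cassels--Tate pairing that we need. Section \ref{twistplace} describes the local conditions at primes dividing $d$ and shows that Selmer classes ramify in general position. In Section \ref{equi} we prove the invariance properties of the pairings, and in Section \ref{pfofmain} we deduce the three theorems.

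\section{Selmer Groups}\label{bg}

The Cassels--Tate pairing $\langle\ ,\ \rangle$ on $\Sel(E)$ is alternating, its kernel is the maximal divisible subgroup, and dual isogenies are adjoint under it \cite{Cas}, \cite[I.6]{Milne}. The form $P_k$ is given by $P_k(2^{k-1}s,t)=\langle s,t\rangle\in\frac12\Z/\Z=\F_2$. In the next lemma $\phi:E\to E'$ is any 2-isogeny, and $X_n$ and $Y_n$ are defined as above.

\begin{lemma}\label{alg}
\begin{enumerate}[(i)]
\item The rule $p_n(\pi^ns,z)=\langle s,z\rangle$ defines a symmetric pairing on $X_n\oplus Y_n$ with radical $X_{n+1}\oplus Y_{n+1}$. For $n$ even, $X_n$ and $Y_n$ are orthogonal. For $n$ odd, each is isotropic.
\item We have $V_k(E)\cap X_0=X_{2k-2}$ and $\phi V_k(E)=Y_{2k-1}$. Moreover, $p_{2k-2}=P_k$ on $X_{2k-2}$, and $p_{2k-1}(\phi v,x)=P_k(v,x)$ for $v\in V_k(E)$ and $x\in X_{2k-1}$.
\item Let $U$ be the orthogonal complement of $Y_{2k-2}$ in $V_k(E')$. Any $x,x'\in X_{2k}$ have $\hatphi$-preimages $w,w'\in U$, and for all such preimages $P_{k+1}(x,x')=P_k(w,w')$.
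\item If $X_0=0$, then $r_{k+1}(E')=r_k(E)$ for all $k\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\pi$ is self-adjoint and is surjective on the divisible subgroup. Hence the orthogonal complement of $\ker\pi\cap\operatorname{im}\pi^n$ is $\operatorname{im}\pi+\ker\pi^n$, which gives (i). Part (ii) is immediate from $\pi^2=2$.

For (iii), write $x=2^ks$ and put $w=2^{k-1}\phi s\in V_k(E')$. Then $\hatphi w=x$, and $P_k(w,w')=\langle s,\hatphi w'\rangle$ for all $w'\in V_k(E')$. So $w\in U$ and the formula holds for this $w$. Any other preimage in $U$ differs from $w$ by an element of $Y_{2k-2}$, which is orthogonal to $U$.

If $X_0=0$, then (i) gives $y_{2k}=y_{2k-1}$, and (iv) follows from (ii).
\end{proof}

We compute the pairing as follows. This is its Weil pairing definition (see \cite[I.6]{Milne} or \cite[\S3]{MS}) in the case where the first class has a global lift.

\begin{lemma}\label{formula}
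Let $\alpha:B\to A$ be a 2-isogeny or multiplication by $2$, and let $s,t\in\Sel(A)$. Suppose that $f$ is a cocycle in $B[2^\infty]$ such that $\alpha f$ represents $s$, and that $g$ is a cocycle in $A[\hat\alpha]$ representing $t$. At each place $v$, choose a local cocycle $f_v$ in $B[2^\infty]$ that satisfies the Selmer condition and has $\alpha f_v=\alpha f$. Then
\[
\langle s,t\rangle=\sum_v\operatorname{inv}_v\big((f-f_v)\cup g\big).
\]
\end{lemma}

\section{Local Conditions and Ramification at Twisted Primes}\label{twistplace}

\subsection{Local Conditions}
Fix a 2-power isogeny class of curves with a rational point of order two. Let $S$ be a finite set of places that contains $2$, $\infty$, and the bad primes, and is so large that the two-division fields of these curves have trivial $S$-class group. Let $\G_0\subset\Q^\times/(\Q^\times)^2$ be generated by $-1$ and the primes in $S$. Let $K_1$ be generated by the 4-torsion of the curves and the square roots of the elements of $\G_0$. A prime is \textbf{totally split} if it splits completely in $K_1$.

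We identify square classes with characters valued in $\F_2$, and write them and all quadratic symbols additively. For a square class $z$, let $z_p\in\F_2$ be its valuation at $p$, and let $h_p(z)$ be the Hilbert symbol $(z,-d)_p$. Put $\epsilon_p=(p-1)/2\in\F_2$.

For twists of our curves, the cocycle $f$ of Lemma \ref{formula} exists for any given $\alpha f$ and can be taken unramified outside $\Sigma=S\cup\{p:p\mid d\}$. Indeed, the obstruction is a locally trivial class in $H^2(\Gal(\Q_\Sigma/\Q),B[\alpha])$. The module $B[\alpha]$ is either trivial or induced from $\F_2$ over a two-division field. So the obstruction vanishes by Poitou--Tate duality and the choice of $S$.

Let $p\notin S$ divide $d$, and let $\sigma_p$ generate tame inertia at $p$. Then $\sigma_p$ acts on $A^d[2^\infty]$ as $-1$, and a cocycle satisfies the Selmer condition at $p$ exactly when it is locally a coboundary.

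\begin{lemma}\label{localconds}
Let $\tau$ be a Frobenius element at $p$ fixing $\sqrt d$, so that $z(\tau)=h_p(z)$ for each square class $z$. Let $v$ be a cocycle in $A[2]$.
\begin{enumerate}[(i)]
\item Suppose that $p$ splits completely in $\Q(A[2])$, and write the action of $\tau$ on $A[4]$ as $1+2\theta_p$ with $\theta_p\in\operatorname{End}A[2]$. Then $v$ satisfies the Selmer condition at $p$ if and only if $v(\tau)=\theta_pv(\sigma_p)$.
\item Suppose that $v$ satisfies the Selmer condition at $p$ and has values in the kernel of a 2-isogeny $A\to B$. If $v(\sigma_p)\ne0$, then $p$ splits completely in $\Q(B[2])$.
\end{enumerate}
\end{lemma}
\begin{proof}
The condition says that $v(\sigma_p)=-2P$ and $v(\tau)=(\tau-1)P$ for some $P\in A[4]$. This gives (i). In (ii), the image of $P$ in $B[2]$ is fixed by $\tau$ and lies outside the kernel of the dual isogeny.
\end{proof}

\subsection{Grids}
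Let $X\to\infty$ and put $N=\log\log X$. Constants may depend on the isogeny class and on $k$. ``Almost all $d$'' means all but $o(X)$ squarefree $d$ with $|d|\le X$.

Call a prime \textbf{small} if it is at most $\exp(N^3)$. Cut $(\exp(N^3),\infty)$ into intervals whose endpoints have ratio $1+1/\log X$. An interval, and each prime in it, is \textbf{medium} if $0.1N<\log\log t<0.2N$ throughout the interval, and \textbf{large} if $\log\log t>0.7N$ throughout.

A \textbf{grid} is a set $\Xi=\{d_1p_1\cdots p_n:p_i\in\Xi_i\}$. Here $d_1$ is a fixed squarefree integer with only small prime factors, and $\Xi_i$ consists of the primes in one interval with one Frobenius class in $\Gal(K_1/\Q)$. Different $i$ have different intervals. The square class of $d$ at each place of $S$ is constant on a grid.

By the Landau--Page theorem, at most one real primitive character of conductor at most $\exp(N^4)$ has a real zero exceeding $1-c/N^4$. We only use grids contained in $[-X,X]$ with the following properties:
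\begin{itemize}
\item $n\le2N$, and $d_1$ has at most $N^{1/4}$ prime factors;
\item each Frobenius class occurs for $\gg N$ medium and $\gg N$ large $\Xi_i$;
\item the exceptional conductor, if it exists, has a prime factor that is outside $S$ and does not divide $d_1$.
\end{itemize}
These grids are disjoint and cover almost all $d$. Indeed, the proportion of $d$ with two prime factors in one interval, or with $|d|$ within a factor $(1+1/\log X)^{2N}$ of $X$, is $O(N/\log X)$. The first two properties follow from the Tur\'an--Kubilius inequality. The third holds for almost all $d$ because the exceptional conductor tends to infinity.

We use the effective Chebotarev theorem \cite{LO} together with Stark's theorem \cite{Stark} that an exceptional zero comes from a quadratic subfield. Let $D$ be the discriminant of a Galois field of bounded degree, and suppose $\log y\ge(\log|D|)^3$. Then the sum of a bounded class function over the Frobenius elements of primes up to $y$ has its expected value, up to $O(ye^{-c\sqrt{\log y}})$ and a term from the exceptional zero. The latter term is proportional to the inner product of the function with one quadratic character.

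For primes $p<q$ outside $S$ dividing $d$, call the Legendre symbol $(p/q)$ \textbf{free} if $p$ is not small or $q$ is large.

\begin{lemma}\label{symbols}
On a grid, up to $o(1)$ in total variation, the free symbols are jointly uniform and independent of the remaining symbols.
\end{lemma}
\begin{proof}
There are $\exp(O(N^2))$ products of symbols. It suffices to show that each product involving a free symbol has mean $O(\exp(-cN^3))$. If it involves a symbol between two primes that are not small, fix the other primes and apply the bound
\[
\sum_{m\le M}\sum_{m'\le M'}a_mb_{m'}\Big(\frac m{m'}\Big)\ll MM'\min(M,M')^{-1/32}
\]
of \cite[Lemma 4]{HB1}, for bounded coefficients supported on odd integers. Otherwise, fix everything except one large prime $q$ occurring in a free symbol. We are left with $(z/q)$, where $z$ is a nonempty product of small primes outside $S$. Chebotarev's theorem for $K_1(\sqrt z)$ applies, and the third property of grids controls the exceptional zero.
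\end{proof}

A union bound over $\exp(O(N^{1/4}))$ classes now shows that almost all $d$ have this property:
\begin{equation}\label{smallz}
\begin{minipage}{0.85\textwidth}
If $z$ is supported on $S$ and the small primes dividing $d$, and $h_p(z)=0$ for all large totally split $p\mid d$, then $z\in\G_0$.
\end{minipage}
\end{equation}
We will also use that, for $z$ supported on $\Sigma$ and $p\mid d$ not small,
\begin{equation}\label{hp}
h_p(z)=\sum_{q\ne p}(z_q+z_p)\Big(\frac qp\Big)+(\text{terms from $-1$ and the small primes}),
\end{equation}
where $q$ runs over the prime factors of $d$ that are not small.

The next lemma is recorded in \cite[\S1.1]{Sm3}; see also \cite{KK}. We include the short proof.

\begin{lemma}\label{unbalanced}
Let $\psi:A\to B$ be an unbalanced 2-isogeny with $\Q(B[2])\neq\Q$. Let $n_A$ and $n_B$ count the odd primes of good reduction dividing $d$ that split completely in $\Q(A[2])$ and in $\Q(B[2])$. Then $\Sel(A^d)[\psi]=0$ for almost all $d$ with $n_A\ge n_B$.
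\end{lemma}
\begin{proof}
By the Erd\H{o}s--Kac theorem we may assume $n_A-n_B\ge N^{1/3}$. By Lemma \ref{localconds}(ii), there are $2^{n_B+O(N^{1/4})}$ candidate square classes $z$. Suppose $z_q=1$ for some $q$ that is not small. There is also a large $q'\mid d$ with $z_{q'}=0$. Varying the symbols $(q/p)$ and $(q'/p)$ in \eqref{hp}, we see that $z$ passes the conditions of Lemma \ref{localconds}(i) with probability at most $2^{-n_A+O(N^{1/4})}$. So for almost all $d$ no such $z$ passes.

By \eqref{smallz}, any remaining Selmer class lies in $\G_0$. It is a residue modulo every large $p\mid d$ that splits in $\Q(A[2])$, and hence is a square in $\Q(A[2])$. Such a class is the coboundary of a point of $A[2]$.
\end{proof}

\subsection{Ramification of Selmer Classes}
We return to the balanced isogeny $\phi:E\to E'$. It is the last step in a maximal path of balanced isogenies $E_0\to\dots\to E_m$, where $m\in\{1,2\}$, $E=E_{m-1}$, and $E'=E_m$. Put $K=\Q(E[2])$ and $\Delta=\Gal(K/\Q)$. If $K\ne\Q$, then $m=1$ and we write $\Delta=\{1,\gamma\}$. The field $K$ is real: for $E:y^2=x(x^2+ax+b)$ it equals both $\Q(\sqrt b)$ and $\Q(\sqrt{a^2-4b})$.

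Choose bases $e_1,e_2$ of each $E_i[2]$ so that the forward isogenies send $(e_1,e_2)$ to $(0,e_2)$ and their duals send $(e_1,e_2)$ to $(e_1,0)$. Put $\V_i=V_1(E_i^d)$, and let $L:\V_i\to\V_0$ and $R:\V_i\to\V_m$ be induced by the isogenies along the path. Define
\[
X^+=\ker(\V_{m-1}\to\V_m)=X_0,\qquad X^-=\ker(\V_1\to\V_0).
\]
Their elements are represented by cocycles $xe_1$ and $ye_2$, with $x$ and $y$ square classes.

If $m=1$, then $X^-=Y_0$. If $m=2$, then $X^+\cap X^-=0$ for $d$ in a grid. This follows from the exact sequence
\[
0\to E_1^d[2^\infty]\to E_0^d[2^\infty]\oplus E_2^d[2^\infty]\to E_1^d[2^\infty]\to0,
\]
since the invariants of the last term are $E_1[2]$ and come from $E_0[2]\oplus E_2[2]$. In both cases $L$ is injective on $X^+$ and $R$ is injective on $X^-$.

For $p$ split in $K$, the maps $\theta_p$ commute with the isogenies and have trace $\epsilon_p$. So Selmer cocycles $ae_1+be_2$ in $E_0[2]$ and $b'e_1+a'e_2$ in $E_m[2]$ satisfy equations of the form
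\begin{equation}\label{eqs}
\begin{aligned}
h_p(a)&=\beta_pa_p+\delta_pb_p,&h_p(b)&=(\beta_p+\epsilon_p)b_p,\\
h_p(a')&=(\beta_p+\epsilon_p)a'_p+\delta'_pb'_p,\qquad&h_p(b')&=\beta_pb'_p.
\end{aligned}
\end{equation}
When $K\neq\Q$ we use these only with $b=b'=0$. When $K=\Q$, the coefficients $\beta,\delta,\delta',\epsilon$ are characters in $\G_0$. A line is then stable under every $\theta_p$ exactly when the quotient by it has full two-torsion. Since $E_0$ and $E_m$ each have only one balanced isogeny,
\begin{equation}\label{delta}
\delta,\delta'\notin\{0,\epsilon\}.
\end{equation}

Each $v\in\V_i$ is represented by a cocycle in $E_i[2]$. Its values $v(\sigma_p)$, for $p\mid d$ outside $S$, are well defined up to adding one rational 2-torsion point to all of them. Suppose that for some $p_0$ the values $v(\sigma_{p_0})$ are rational for all $i$ and $v$. We may then \textbf{normalize} by requiring $v(\sigma_{p_0})=0$. Normalized values commute with the isogenies, so
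\[
v(\sigma_p)=\lambda_p(Lv)e_1+\mu_p(Rv)e_2
\]
for a unique pair $(\lambda_p,\mu_p)\in\T=\V_0^*\oplus\V_m^*$, which we call the \textbf{type} of $p$. The group $\Delta$ acts on $\T$ through its action on the $E_i[2]$. Explicitly, $(1+\gamma)(\lambda,\mu)=(\mu R,\lambda L)$.

\begin{proposition}\label{types}
Fix $k\ge1$. For almost all $d$, the following statements about the totally split prime factors of $d$ hold, for every choice of the $\sigma_p$.
\begin{enumerate}[(i)]
\item There is a normalization for which $k$ medium primes have type $0$, the types of the medium primes generate $\T$ over $\F_2[\Delta]$, and so do the types of the large primes.
\item If $K\ne\Q$, every linear form on $X^+\oplus X^-$ equals $(x,y)\mapsto x_p+y_p$ for some medium $p$ and also for some large $p$.
\item If $K=\Q$ and $(x,y)\in X^+\oplus X^-$ is nonzero, then $x_p+y_p$ is not constant on the large primes.
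\end{enumerate}
\end{proposition}
\begin{proof}
If $K=\Q$, put $D=\V_0\oplus\V_m$ and normalize at one large prime. If $K\ne\Q$, put $D=X^+\oplus X^-$. An element of $D$ gives a solution $(a,b,a',b')$ of \eqref{eqs}. By Lemma \ref{localconds}, it is unramified at the prime factors of $d$ outside $S$ that are inert in $K$. Let $I$ be the set of prime factors of $d$ that are not small and split in $K$. Call $z$ \textbf{flat} if $z_p$ is constant on $I$.

\emph{Step 1.} For almost all $d$, every non-flat linear combination $z$ of the coordinates of a solution is unbiased. By this we mean that $z_p=1$ for a proportion $\frac12+O(N^{-1/10})$ of the medium primes in each Frobenius class in $I$, and likewise for the large primes.

To see this, consider tuples whose valuation vectors on $I$ span a space of dimension $j\le4$ modulo constants. By Hoeffding's inequality, at most $2^{j|I|}\exp(O(N^{1/4})-cN^{4/5})$ of them have a biased non-flat combination. Given one, choose $j+1$ primes $q\in I$ on which this space and the constants remain independent. For each other $p\in I$, varying the symbols $(q/p)$ in \eqref{hp} moves the left sides of \eqref{eqs} through a space of dimension at least $j$. So the tuple is a solution with probability at most $2^{-j(|I|-j-1)}$, and Lemma \ref{symbols} proves the claim.

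\emph{Step 2.} For almost all $d$, every flat combination $z$ lies in $\G_0$. Indeed, $h_p(z)=0$ for totally split $p$, because $\theta_p=0$. If $z_p=0$ on $I$, then \eqref{smallz} applies. Otherwise the normalization forces $K\ne\Q$. Then $z+d$ is one of $\exp(O(N^{1/4}))$ classes, each ramified at a large inert prime. Each is a residue modulo all large totally split $p\mid d$ with probability at most $2^{-cN}$.

It follows that for flat $z$, the value $h_p(z)$ is constant on each Frobenius class in $I$. By Step 1, \emph{the combination of coordinates that expresses $h_p(z)$ on any one class is again flat.}

\emph{Step 3.} If $a+a'$ is flat, then the element of $D$ is zero. By Step 2, $\epsilon a'+\delta b+\delta'b'$ is flat for each value of $(\epsilon,\delta,\delta')$ that occurs.

Suppose $K\neq\Q$. Since $K$ is real, $\epsilon=1$ occurs, so $a'$ and $a$ are flat.

Suppose $K=\Q$. By \eqref{delta} we can take $(\epsilon,\delta)=(0,1)$, so $b+cb'$ is flat for some $c\in\F_2$. Applying Step 2 to it on a class with $\epsilon=1$ shows that $b$ is flat. Taking $(\epsilon,\delta')=(0,1)$ shows that $b'$ is flat, and taking $\epsilon=1$ shows that $a'$ and $a$ are flat.

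In both cases all coordinates lie in $\G_0$. By \eqref{eqs}, they are residues modulo every prime in $I$, and so are squares in $K$. The cocycles are therefore coboundaries of 2-torsion points.

\emph{Step 4.} By Smith's distribution of $r_1$, we may assume $\dim\V_i\le\log\log N$ for all $i$. By Steps 1 and 3 and Fourier inversion, every linear form on $D$ is then given by $a_p+a'_p$ for at least $N/(\log N)^{O(1)}$ totally split medium primes, and for as many large ones. This proves (ii), (iii), and the case $K=\Q$ of (i).

Let $K\ne\Q$. At a prime giving the zero form on $D$, every $v(\sigma_p)$ is killed by the relevant isogeny, and so is rational. By the pigeonhole principle, $k$ such medium primes have the same values for all $v$. We normalize at these. Finally, $\T/(1+\gamma)\T=D^*$, so the types generate $\T$ by Nakayama's lemma.
\end{proof}

\section{Equidistribution of the Cassels--Tate Pairings}\label{equi}

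\subsection{A Free Presentation}
Let $G$ be the maximal pro-2 quotient of $\Gal(\overline\Q/\Q)$. All our actions and cocycles factor through $G$. For each place $v$, let $D_v$ be the maximal pro-2 quotient of the local Galois group, with a map to $G$ and a finite set of generators. For odd $p$, the generators are $\sigma_p$ and a Frobenius element $\tau_p$, which no longer depends on $d$. We choose the maps $D_p\to G$ as follows.

\begin{lemma}\label{choice}
Fix $C$. For large $X$, the maps $D_p\to G$ can be chosen with the following property. Let $\theta:G\to H$ be a surjection with $|H|\le C$, unramified outside $S$ and at most $C$ medium primes. Let $\Phi:H\to\{\pm1\}$ have mean zero on every coset of $[H,H]$. Then the mean of $\Phi(\theta(\tau_p))$ over the primes of any large interval meeting $[1,X]$ is $O(\exp(-(\log X)^{1/4}))$.
\end{lemma}
\begin{proof}
Conjugate the maps by independent Haar-random elements of $G$. The expectation of $\Phi(\theta(\tau_p))$ is a class function orthogonal to all linear characters of $H$. By Chebotarev's theorem, its sum over an interval near $y$ is $O(ye^{-c\sqrt{\log y}})$. By Hoeffding's inequality, the actual sum differs from this by more than $y^{2/3}$ with probability $O(\exp(-cy^{1/3}))$. There are only $X^{O(1)}$ sums to consider.
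\end{proof}

The group $G$ is generated by the $\sigma_p$ for odd $p$, together with two elements of inertia at $2$ that generate $\Gal(\Q(\zeta_8)/\Q)$. Let $F$ be the free pro-2 group on these generators, converging to $1$. Every quadratic character of $F$ factors through $G$. Once and for all, we lift the generators of each $D_v$ to $F$, with $\sigma_p$ lifted to itself.

\begin{lemma}\label{factor}
A continuous homomorphism $\theta$ from $F$ to a finite 2-group factors through $G$ if, for every $v$, its values on the lifted generators of $D_v$ define a homomorphism on $D_v$.
\end{lemma}
\begin{proof}
By induction, $\theta$ factors through $G$ modulo a central subgroup of order $2$. The obstruction to lifting this map is a Brauer class, and it vanishes everywhere locally. So a lift to $G$ exists. It differs from $\theta$ by a quadratic character of $F$, which factors through $G$.
\end{proof}

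We apply this to cocycles, viewed as homomorphisms to a semidirect product. A cocycle on $F$ may be prescribed freely on finitely many generators, with value $0$ on the rest. Thus a Selmer cocycle for $E_i^d$ is the same thing as a tuple of values on the generators belonging to $\Sigma$ for which the resulting cocycle on $F$ satisfies the local conditions at $\Sigma$. Indexing the prime factors of $d$ by their intervals lets us compare such tuples for different $d$ in a grid.

\subsection{Cells}
Fix $k\ge0$ and a grid. Choose $k+2$ of its sets of primes, all totally split, and index them by $J=\{1,\dots,k,a,b\}$. We require $\Xi_a$ to be large and the others to be medium. Fix all other prime factors of $d$, and let $q=(q_j)\in\prod_{j\in J}\Xi_j$ vary. Write $d=d'\prod_jq_j$, let $\chi_j:G\to\F_2$ be the character of $\Q(\sqrt{q_j})$, and let $\chi':G\to\{\pm1\}$ be that of $\Q(\sqrt{d'})$.

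Let $\Gamma$ be the Galois group of the field generated by all the $E_i[2^{k+2}]$, and put
\[
B=(\Z/2^{k+1}\Z)[\Gamma][T_j:j\in J]/(T_j^2+2T_j).
\]
We let $g\in F$ act on $B$ by left multiplication by $\chi'(g)\,g\prod_j(1+T_j)^{\chi_j(g)}$. For a generator $g$, the \textbf{Fox derivative} $\partial_g:F\to B$ is the cocycle equal to $1$ on $g$ and to $0$ on the other generators. Write
\[
\partial_g(w)=\sum_{I\subset J}c_I(w,g)\prod_{j\in I}T_j.
\]
Setting every $T_j=-2$ recovers the twisted action. So a cocycle $f:F\to E_i^d[2^{k+1}]$ satisfies
\begin{equation}\label{fox}
f(w)=\sum_g\sum_{|I|\le k}(-2)^{|I|}c_I(w,g)f(g).
\end{equation}
Setting $T_j=0$ for $j\notin I$ shows that \emph{$c_I(w,g)$ depends only on $w$, on $g$, and on the $q_j$ with $j\in I$.}

Let $g$ run over the generators of $F$ belonging to $\Sigma$, and let $w$ run over the lifted generators of $D_v$ for $v\in\Sigma$. For $|I|\le k$, the coefficient $c_I(w,g)$ can depend on all $k+2$ coordinates of $q$ only if
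\[
w=\tau_{q_i},\qquad g=\sigma_{q_j},\qquad i\ne j,\qquad I=J\setminus\{i,j\}.
\]
Let $Y_{ij}(q)\in\F_2[\Delta]$ be the reduction of this coefficient. A \textbf{cell} is a set of $q$ obtained by prescribing all the other $c_I(w,g)$ with $|I|\le k$, together with the images of the $\tau_{q_j}$ in $\Gamma$. There are $\exp(O(N^2))$ cells. Each condition defining a cell is independent of at least one coordinate.

The augmentation of $c_\emptyset(w,g)$ modulo $2$ is the exponent of $g$ in $w$. So if $k\ge1$, the $\chi_j(w)$ and the action of each $w$ on $E_i^d[2^{k+2}]$ are constant on a cell. Below, $e(\ ,\ )$ denotes the Weil pairing on 2-torsion.

\begin{lemma}\label{variation}
Let $k\ge1$. For each curve in the path, the set of tuples defining Selmer cocycles killed by $2^k$ is constant on a cell, and so are $P_1,\dots,P_{k-1}$. For $v,v'\in V_k$, represented by cocycles in the 2-torsion,
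\[
P_k(v,v')-\sum_{i\ne j}e\big(Y_{ij}(q)v(\sigma_{q_j}),\,v'(\sigma_{q_i})\big)
\]
is constant on the cell.
\end{lemma}
\begin{proof}
For a tuple killed by $2^k$, the terms of \eqref{fox} with $|I|=k$ vanish. So its values on all the $w$ are constant on the cell. The local conditions are also constant, which proves the first assertion.

At one point $q^0$ of the cell, choose a cocycle $f$, unramified outside $\Sigma$, such that $2f$ is a Selmer cocycle and $2^kf=v$. Choose local cocycles as in Lemma \ref{formula}. At another point $q$, define $f$ by the same values on the generators of $F$, and define the local cocycles at $\Sigma$ by the same values on the local generators. By \eqref{fox}, the only values $f(w)$ that change are the $f(\tau_{q_i})$. They change by the 2-torsion points
\[
\eta_i=\sum_{j\neq i}\big(Y_{ij}(q)-Y_{ij}(q^0)\big)v(\sigma_{q_j}).
\]
Locally this adds an unramified cocycle, so $f$ still factors through $G$ by Lemma \ref{factor}. Here we use that $\sigma_{q_i}^2$ acts trivially and is killed by $f$, so the tame relation does not depend on $q_i$.

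The Hilbert pairing at an odd prime is determined by the values of the characters on $\sigma_p$ and $\tau_p$ and by $p$ modulo $4$. Hence the local term at $q_i$ in Lemma \ref{formula} changes by $e(\eta_i,v'(\sigma_{q_i}))$. The other terms at $\Sigma$ are unchanged, and those outside $\Sigma$ vanish. For the lower pairings the same argument applies, with all $\eta_i=0$.
\end{proof}

\begin{lemma}\label{cancel}
Let $\ell_1,\ell_2$ be linear forms on $\F_2[\Delta]$ with $\ell=\ell_1+\ell_2\ne0$. If $k=0$, assume that $K\ne\Q$ and $\ell(1+\gamma)=1$. Then every cell $\Omega$ satisfies
\[
\sum_{q\in\Omega}(-1)^{\ell_1(Y_{ab}(q))+\ell_2(Y_{ba}(q))}\ll\exp\big(-c(\log X)^{1/10}\big)\prod_{j\in J}|\Xi_j|.
\]
\end{lemma}
\begin{proof}
By a cube we mean a product of pairs $\{q_j,q_j'\}$ with $q_j\ne q'_j$. Choices with some $q_j=q_j'$ have negligible proportion.

\emph{A Galois cocycle.} Let $\Omega^\circ$ be defined by those conditions of $\Omega$ that do not involve $q_a$. Take a cube in the coordinates other than $a$, with all vertices in $\Omega^\circ$. Put
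\[
\Lambda=\F_2[\Delta][T_1,\dots,T_k]/(T_1^2,\dots,T_k^2),
\]
and let $g\in G$ act by $g\prod_{j\le k}(1+T_j)^{\chi_j(g)+\chi'_j(g)}$, where $\chi_j'$ belongs to $q_j'$. Let $\xi_b:F\to\Lambda$ be the cocycle equal to $1$ on $\sigma_{q_b}$ and $\sigma_{q_b'}$, and to $0$ on the other generators.

For $I\subset\{1,\dots,k\}$, the coefficient of $\prod_{j\in I}T_j$ in $\xi_b(w)$ is the sum of the reductions of $c_I(w,\sigma_{q_b})$ over the $2^{|I|+1}$ choices of primes in the coordinates $I\cup\{b\}$. To see this, use separate variables for $q_j$ and $q'_j$ and then identify them. Monomials containing both variables become zero.

It follows that $\xi_b$ vanishes on the generators of $D_v$ for $v\in S$, since each coefficient is a sum of an even number of equal terms. At $p=q_j$ or $q_j'$ with $j\le k$, the same reasoning applies whenever $j\notin I$. So $\xi_b(\tau_p)$ lies in $T_j\Lambda$, which is fixed by inertia, and $\xi_b$ is an unramified local cocycle. At $q_b$ and $q_b'$, the decomposition group acts trivially on $\Lambda$, so any values are allowed. By Lemma \ref{factor}, $\xi_b$ factors through $G$.

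\emph{Reciprocity.} Now take a cube in all $k+2$ coordinates, contained in $\Omega$. We obtain both $\xi_b$ and the analogous cocycle $\xi_a$. The ring $\Lambda$ is the group ring of an elementary abelian 2-group, so the coefficient of the identity in $\nu\nu'$ is a perfect invariant pairing $[\nu,\nu']$.

For $\nu\in\Lambda$, the local invariants of $\nu\xi_a\cup\xi_b$ sum to zero. They vanish on $S$, and at the other primes where both cocycles are unramified. At $q_a$ the invariant is $[\nu,\xi_b(\tau_{q_a})]$, at $q_b$ it is $[\nu,\xi_a(\tau_{q_b})]$, and similarly at $q_a'$ and $q_b'$. Hence
\[
\xi_b(\tau_{q_a})+\xi_b(\tau_{q_a'})=\xi_a(\tau_{q_b})+\xi_a(\tau_{q_b'}).
\]
Comparing coefficients of $T_1\cdots T_k$ shows that $Y_{ab}$ and $Y_{ba}$ have the same sum over the vertices of the cube.

\emph{Cauchy--Schwarz.} Let $\varphi$ be the summand, extended by zero outside $\Omega$, and put $\varphi'=1_\Omega(-1)^{\ell(Y_{ab})}$. By $k+2$ applications of Cauchy--Schwarz, the $2^{k+2}$-th power of the mean of $\varphi$ is at most the mean over $(q,q')$ of the product of $\varphi$ over the vertices. By reciprocity we may replace $\varphi$ by $\varphi'$ in this product. For fixed $q'$, every factor other than $\varphi'(q)$ is independent of some coordinate of $q$. It therefore suffices to bound the mean of
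\[
1_{\Omega^\circ}(q)\,(-1)^{\ell(Y_{ab}(q))}\prod_{j\in J}\varphi_j(q),
\]
where $|\varphi_j|\le1$ and $\varphi_j$ is independent of $q_j$.

At the cost of a bounded factor, let $q_a$ run over all primes in its interval, absorbing the condition $q_a\in\Xi_a$ into $\varphi_b$. Applying Cauchy--Schwarz in the other $k+1$ coordinates removes the $\varphi_j$ with $j\neq a$. We are reduced to bounding, for each cube in $\Omega^\circ$, the mean over $q_a$ of $\Phi(\theta(\tau_{q_a}))$. Here
\[
\theta:G\to H=\Lambda\rtimes\big(\Delta\times(\Z/2\Z)^k\big)
\]
is the homomorphism given by $\xi_b$, and $\Phi(\nu,g)=(-1)^{\ell(Y)}$ with $Y$ the coefficient of $T_1\cdots T_k$ in $\nu$.

The map $\theta$ is surjective, because the conjugates of $\theta(\sigma_{q_b})$ span $\Lambda$. The commutator subgroup $[H,H]$ contains the augmentation ideal of $\Lambda$. By hypothesis this ideal contains an element $T_1\cdots T_kY$ with $\ell(Y)=1$, and multiplication by it changes the sign of $\Phi$. Lemma \ref{choice} completes the proof.
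\end{proof}

\subsection{The Higher Pairings}
For $k\ge1$, a \textbf{stratum of level $k$} is a subset of a grid obtained by prescribing, for every $i$, the tuples that define Selmer cocycles in $E_i[2]$ and the pairings $P_1,\dots,P_{k-1}$ of $E_i^d$. A grid has $\exp(O(N^2))$ strata. The spaces $\V_i$ and $V_k(E_i^d)$, and the maps $L$ and $R$, are constant on a stratum. A bilinear form $C$ on $\V_0\times\V_m$ gives an alternating form on every $\V_i$ by
\[
f_C(v,v')=C(Lv,Rv')+C(Lv',Rv).
\]

\begin{proposition}\label{invariance}
Almost all $d$ lie in strata of level $k$ with the following property. Up to $o(1)$ in total variation, the joint law on the stratum of the forms $P_k$ of $E_0^d,\dots,E_m^d$ is invariant under the group of simultaneous translations by the $f_C$.
\end{proposition}
\begin{proof}
We may keep only the strata that satisfy Proposition \ref{types}(i), have $\dim\V_i\le\log\log N$, and have density at least $\exp(-N^3)$ in their grid. Let $t$ be a linear functional on tuples of alternating forms on the $V_k(E_i^d)$, with $t(f_C)\ne0$ for some $C$. By Fourier inversion, it suffices to show that the sum of $(-1)^{t(P_k)}$ over the stratum is $O(|\Xi|\exp(-c(\log X)^{1/10}))$.

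View types as maps $\V_i\to E_i[2]$. For $\alpha,\alpha'\in\T$, put
\[
s(\alpha,\alpha')(v,v')=e(\alpha'v,\alpha v')+e(\alpha v,\alpha'v').
\]
This is bilinear in $\alpha$ and $\alpha'$, and $s(Y\alpha,\alpha')=s(\alpha,Y\alpha')$ for $Y\in\F_2[\Delta]$. Also $s((\lambda,0),(0,\mu))=f_{\lambda\otimes\mu}$. Since the types generate $\T$, there are a large index $a$ and a medium index $b$, with types $\alpha$ and $\alpha'$, such that the linear form $\ell(Y)=t(s(\alpha,Y\alpha'))$ is nonzero.

Take $1,\dots,k$ to be medium indices of type $0$, and fix all the other primes. By Lemma \ref{variation}, the part of the stratum that remains is a union of cells. In the formula of that lemma only the terms with $\{i,j\}=\{a,b\}$ survive. So on each cell
\[
t(P_k)=\text{constant}+\ell_1(Y_{ab})+\ell_2(Y_{ba}),\qquad\ell_1+\ell_2=\ell.
\]
Now apply Lemma \ref{cancel} and sum over the $\exp(O(N^2))$ cells.
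\end{proof}

\subsection{The Pairings on the Isogeny Selmer Groups}
Every $f_C$ vanishes on $X^+$ and on $X^-$, so the restrictions of $P_1$ to these spaces need a separate argument.

\begin{proposition}\label{first}
Choose bases of $X^+$ and $X^-$ uniformly at random. Up to $o(1)$ in total variation, the matrices of the Cassels--Tate pairing on $X^+$ and on $X^-$ are independent uniformly random alternating matrices, conditionally on $\dim X^\pm$ and, if $m=2$, on $r_1(E^d)$.
\end{proposition}
\begin{proof}
Suppose first that $K\ne\Q$. Within a grid, prescribe the tuples defining the Selmer cocycles $xe_1$ and $ye_2$. Let $t$ be a nonzero functional on pairs of alternating forms on $X^+$ and $X^-$. By Proposition \ref{types}(ii), for almost all $d$ there are a large index $a$ and a medium index $b$ such that $t$ is nonzero on the pair of forms $z_{q_a}z'_{q_b}+z_{q_b}z'_{q_a}$.

Use the cells with $k=0$, each divided in two by the value of $(q_b/q_a)$. This symbol is the augmentation of $Y_{ab}$ and of $Y_{ba}$. On each half, the prescribed tuples are constant by \eqref{fox}, and $Y_{ab}$ and $Y_{ba}$ vary only by multiples of $1+\gamma$.

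Compute $\langle z,z'\rangle$ by Lemma \ref{formula}, using a lift $f$ of $z$ to the 2-torsion of the isogenous curve. The point $(1+\gamma)f(\sigma_p)$ is nonzero exactly when $z_p=1$. The proof of Lemma \ref{variation} then shows that on each half
\[
\langle z,z'\rangle=\text{constant}+m_{ab}z_{q_b}z'_{q_a}+m_{ba}z_{q_a}z'_{q_b},
\]
where $m_{ij}$ is the coefficient of $\gamma$ in $Y_{ij}$. Detecting the value of $(q_b/q_a)$ by characters adds a multiple of the augmentation to $\ell_1$, which leaves $\ell(1+\gamma)=1$. So Lemma \ref{cancel} applies, and we conclude as in Proposition \ref{invariance}.

Now suppose that $K=\Q$. The class $xe_1\in X^+$ lifts to the cocycle $xe_1$ in $E_m[2]$, and $ye_2\in X^-$ lifts to $ye_2$ in $E_0[2]$. Lemma \ref{formula} and \eqref{eqs} give
\begin{equation}\label{explicit}
\langle x,x'\rangle=\sum_p\delta'_px_px'_p+\cdots,\qquad\langle y,y'\rangle=\sum_p\delta_py_py'_p+\cdots.
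\end{equation}
Here $p$ runs over the prime factors of $d$ outside $S$, and the omitted terms depend only on localizations at $S$.

Let $W$ be the span of these primes in $\Q^\times/(\Q^\times)^2$. On $(\G_0\oplus W)\times W$, define
\[
\rho^+(z,w)=\sum_pw_p\big(h_p(z)+\beta_pz_p\big),\qquad\rho^-(z,w)=\rho^+(z,w)+\sum_p\epsilon_pz_pw_p.
\]
The cocycles representing $X^\pm$ are the elements of the left kernel of $\rho^\pm$ that satisfy conditions at $S$. If $m=2$, the Selmer cocycles in $E[2]$ are pairs from the two kernels that satisfy conditions at $S$.

By quadratic reciprocity, the possible systems of Legendre symbols on a grid correspond bijectively to the bilinear forms $\rho^+$ with the following three properties:
\begin{itemize}
\item for $z\in\G_0$, we have $\rho^+(z,w)=\sum_{v\in S}(z,w)_v$;
\item $\rho^+(\beta+d,w)=0$ for all $w$;
\item $\rho^+(w,w')+\rho^+(w',w)=\sum_{p\ne q}\epsilon_p\epsilon_qw_pw'_q$.
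\end{itemize}

Let $I_1$ be the set of large totally split prime factors of $d$, and let $I_2$ be the set of the other large prime factors that are $1$ modulo $4$. Let $W_2\subset\F_2^{I_2}$ consist of the classes that are squares at all places of $S$. It has bounded codimension. For a linear map $\eta:\F_2^{I_1}\to W_2$ that kills the constant vectors, put $g_\eta(z)=z+\eta(z|_{I_1})$.

This involution fixes $\G_0$ and $d$, preserves localizations at $S$, and alters only coordinates with $\epsilon_p=0$. So $\rho^+\mapsto\rho^+\circ(g_\eta\times g_\eta)$ permutes the forms with the three properties, and it has the same effect on $\rho^-$. It changes only symbols involving a prime of $I_1$, and these are free. By Lemma \ref{symbols}, it preserves the law of the symbols up to $o(1)$. It replaces $X^\pm$ by $g_\eta X^\pm$ and preserves the dimensions on which we are conditioning.

Finally, choose $\eta$ uniformly at random. By Proposition \ref{types}(iii), basis vectors of $X^+$ and $X^-$ are translated by independent uniform elements of $W_2$. By \eqref{delta}, both bilinear forms in \eqref{explicit} have rank $\gg N$ on $W_2$. Hence every nontrivial character of the two alternating matrices has mean $O(2^{-cN})$.
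\end{proof}

\section{Proofs of the Main Theorems}\label{pfofmain}

\begin{proof}[Proof of Theorem \ref{CTthm}]
Give $V_1(E^d)$ a random basis, chosen uniformly among those that begin with a basis of $X^+$, followed if $m=2$ by a basis of $X^-$. Put $W^+=X^+\cap V_k(E^d)$. Put $W^-=X^-\cap V_k(E^d)$ if $m=2$, and $W^-=0$ if $m=1$. We condition on the dimensions and on the matrices of $P_1,\dots,P_{k-1}$ for $E^d$, and show that $P_k$ is uniform. All statements hold up to $o(1)$ in total variation.

\emph{The restrictions of $P_k$ to $W^+$ and $W^-$ are uniform and independent.} For $k=1$ this is Proposition \ref{first}. When $m=1$, note that $r_1(E^d)=x_0+y_1$ is determined by $x_0$ and the pairing on $X^-$.

For $k\ge2$, apply Proposition \ref{invariance} at level $k-1$ with $C(v,w)=c(v,Lw)$, where $c$ is any bilinear form on $\V_0$. The map $LR$ vanishes on $\V_i$ for $i<m$, because it factors through multiplication by $2$. So $f_C$ vanishes on every curve of the path except $E'$, where it is $c(Lw,Lw')+c(Lw',Lw)$.

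Translation by $f_C$ therefore preserves $V_k(E^d)$ and the space $U$ of Lemma \ref{alg}(iii). By that lemma, it adds $c(Lx,Lx')+c(Lx',Lx)$ to $P_k$ on $W^+$. Since $L$ is injective on $X^+$, this is an arbitrary alternating form. If $m=2$, the form on $W^-$ is determined in the same way by the pairings of $E$ and $E_0$, and so is unchanged. Reversing the path gives the corresponding statement for $W^-$.

\emph{Given these restrictions, $P_k$ is uniform.} By Proposition \ref{invariance} at level $k$, it suffices to show that the restrictions of the $f_C$ to $V_k(E^d)$ include every alternating form that vanishes on $W^+$ and on $W^-$. On $V_k(E^d)$, the map $L$ has kernel $W^-$ and $R$ has kernel $W^+$. So these restrictions include $\lambda\wedge\mu$ for all linear forms with $\lambda(W^-)=0$ and $\mu(W^+)=0$. Taking a basis adapted to $W^+\oplus W^-$, we see that such forms span the required space.
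\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
The law of $(x_0,y_0,y_1)$ is given by \cite[\S1.1]{Sm3}. By Theorem \ref{CTthm}, we may treat each $P_k$ as uniformly random. Choose a complement to $X_{2k-2}$ in $V_k(E^d)$, and identify it with $Y_{2k-1}$ by $\phi$. The form $P_k$ then consists of three independent uniform blocks, which we reveal in turn using Lemma \ref{alg}.

The first block is an alternating form on $X_{2k-2}$, with radical $X_{2k-1}$. The second restricts to a uniform pairing between $X_{2k-1}$ and $Y_{2k-1}$, with kernels $X_{2k}$ and $Y_{2k}$. After splitting off the nondegenerate parts of these two blocks, what remains is an alternating form on $Y_{2k}$. It equals the restriction of the third block plus a function of the first two, and so it is uniform. Its radical has dimension $r_{k+1}(E^d)-x_{2k}=y_{2k+1}$. These are the stated transition probabilities.
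\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\mu_0$ be the law of the Markov chain $(s_1,s_2,\dots)$ with transition probabilities $\PA$ and initial distribution
\[
\lim_{n\to\infty}\tfrac12\big(\PA(\cdot\,|\,2n)+\PA(\cdot\,|\,2n+1)\big).
\]
Every curve $E$ falls under one of the following four cases.
\begin{enumerate}[(a)]
\item \emph{$E$ has no rational point of order two, or has full two-torsion and no balanced isogeny.} Then $(r_k)_{k\ge1}$ has law $\mu_0$ by \cite[Theorem 1.5]{Sm1}.

\item \emph{$E$ has a balanced isogeny.} Then $E$ is one of the two curves in Theorem \ref{chain}. The law of $(r_k)_{k\geq1}$ is given by that theorem and \eqref{rk}, averaged over the finitely many local square classes. By the block decomposition in the previous proof, the step from $r_k$ to $r_{k+1}$ has law $\PA$, conditionally on the earlier ranks, for all $k\ge2$. This also holds for $k=1$, unless $E$ is an end of a path with $m=2$.

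\item \emph{$E$ has partial two-torsion and is 2-isogenous to a curve $A$ with full two-torsion.} By Lemmas \ref{unbalanced} and \ref{alg}(iv), for almost all $d$ we have $r_{k+1}(E^d)=r_k(A^d)$ for every $k$. The curve $A$ falls under (a) or (b).

\item \emph{$E$ has partial two-torsion and an unbalanced 2-isogeny to a curve $A$ with partial two-torsion.} The conditions $n_E\ge n_A$ and $n_A\ge n_E$ each have density $\frac12$, and their intersection has density zero. By \cite[Theorem 1.4]{Sm2}, the ranks of $E^d$ have law $\mu_0$ on the first set, and the ranks of $A^d$ have law $\mu_0$ on the second. Apply Lemmas \ref{unbalanced} and \ref{alg}(iv) on the second set. We find that $(r_2,r_3,\dots)$ is distributed like $(s_2,s_3,\dots)$ or like $(s_1,s_2,\dots)$, each with probability $\frac12$.
\end{enumerate}
In every case the transitions are $\PA$ for $k\ge3$. This chain reaches $\{0,1\}$ with probability one, and $r_k\le1$ forces $r_{k+1}=r_k$. So convergence for each finite initial segment implies convergence for the whole sequence, and hence for the group $2\,\Sel(E^d)$.

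For the last assertion, let $A$ be an end of a path with $m=2$, such as the target of a balanced isogeny on $X_0(15)$. Then $A$ is the curve $E'$ of Theorem \ref{chain}, and $r_1(A^d)=y_0+x_1$. Given $y_0$ and $x_1$, the probability that $r_2(A^d)=r_1(A^d)$ is
\[
\PV(y_0\,|\,y_0)\cdot2^{-x_1y_0-\binom{x_1}2}.
\]
A random vector is orthogonal to $i$ given vectors with probability at least $2^{-i}$, and with larger probability if they are dependent. So $\PV(n\,|\,n)\ge2^{-\binom n2}$, with strict inequality for $n\ge2$. Since $y_0\ge2$ has positive probability, there is an $r$ with
\[
\mathrm{Prob}(r_2=r\mid r_1=r)>2^{-\binom r2}=\PA(r\,|\,r)
\]
in the family of $A$. By case (c), the same inequality holds for the step from $r_2$ to $r_3$ on either of the two curves with partial two-torsion that are 2-isogenous to $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKLPR} M.~Bhargava, D.~Kane, H.~Lenstra, B.~Poonen, and E.~Rains, \emph{Modeling the distribution of ranks, Selmer groups, and Shafarevich--Tate groups of elliptic curves}, Camb. J. Math. \textbf{3} (2015).

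\bibitem{Cas} J.~W.~S. Cassels, \emph{Arithmetic on curves of genus 1. IV. Proof of the Hauptvermutung}, J. Reine Angew. Math. \textbf{211} (1962).

\bibitem{CL} G.~Chiloyan and \'A.~Lozano-Robledo, \emph{A classification of isogeny-torsion graphs of $\Q$-isogeny classes of elliptic curves}, Trans. London Math. Soc. \textbf{8} (2021).

\bibitem{HB1} D.~R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem}, Invent. Math. \textbf{111} (1993).

\bibitem{HB2} D.~R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem, II}, Invent. Math. \textbf{118} (1994).

\bibitem{Kane} D.~Kane, \emph{On the ranks of the 2-Selmer groups of twists of a given elliptic curve}, Algebra Number Theory \textbf{7} (2013).

\bibitem{KK} D.~Kane and Z.~Klagsbrun, \emph{On the joint distribution of $\Sel_\phi(E/\Q)$ and $\Sel_\hatphi(E'/\Q)$ in quadratic twist families}, arXiv:1702.02687.

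\bibitem{KLO} Z.~Klagsbrun and R.~J. Lemke Oliver, \emph{The distribution of 2-Selmer ranks of quadratic twists of elliptic curves with partial two-torsion}, Mathematika \textbf{62} (2016).

\bibitem{KP} P.~Koymans and C.~Pagano, \emph{Higher R\'edei reciprocity and integral points on conics}, preprint (2020).

\bibitem{LO} J.~Lagarias and A.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977.

\bibitem{Milne} J.~S. Milne, \emph{Arithmetic Duality Theorems}, Academic Press, 1986.

\bibitem{MS} A.~Morgan and A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.

\bibitem{Mor} M.~Morishita, \emph{Milnor invariants and Massey products for prime numbers}, Compos. Math. \textbf{140} (2004).

\bibitem{Sm1} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

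\bibitem{Sm2} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II}, arXiv:2207.05143.

\bibitem{Sm3} A.~Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\bibitem{Stark} H.~M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974).

\bibitem{SD} P.~Swinnerton-Dyer, \emph{The effect of twisting on the 2-Selmer group}, Math. Proc. Cambridge Philos. Soc. \textbf{145} (2008).

\bibitem{X} M.~Xiong, \emph{On Selmer groups of quadratic twists of elliptic curves with a two-torsion over $\Q$}, Mathematika \textbf{59} (2013).

\end{thebibliography}

\end{document}
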